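# The specialisation theorem for fundamental groups of curves at arbitrary moduli points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the specialisation homomorphism between the geometric tame fundamental groups at two distinct points of the moduli space of hyperbolic curves over $\mathbb F_p$ is never an isomorphism. Neither point is assumed to be closed. Consequently, over any algebraically closed field of characteristic $p$, only finitely many hyperbolic curves, up to isomorphism of schemes, have a given tame fundamental group.

**Contents**

§0. Introduction
§1. Tame Cohomology Classes
§2. Existence of Tame Classes
§3. Étale Covers with Bad Reduction
§4. Curves with a Given Fundamental Group
§5. Proof of the Main Theorems

## §0. Introduction

Consider a proper, smooth and connected curve $X$ of genus $g\ge2$ over an algebraically closed field. In characteristic $0$ the étale fundamental group $\pi_1(X)$ records $g$ and nothing more. In characteristic $p>0$ its maximal prime-to-$p$ quotient still depends only on $g$ (cf. [SGA1]). The group itself, however, moves with $X$, and one would like to know how much of $X$ it retains.

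Write $\mathcal M_g$ for the coarse moduli space of curves of genus $g$ over $\mathbb F_p$. For a point $x\in\mathcal M_g$, closed or not, let $\pi_1(x)$ be the fundamental group of the curve given by a geometric point above $x$. If $x\in\overline{\{y\}}$, Grothendieck's theory provides a surjective **specialisation homomorphism** $\mathrm{Sp}_{y,x}:\pi_1(y)\to\pi_1(x)$. After work of Raynaud [R] and Pop–Saïdi [PS], Tamagawa proved the following (cf. [T2], Theorem (8.1)).

**Theorem A.** *If $x$ is a **closed** point and $y\neq x$, then $\mathrm{Sp}_{y,x}$ is not an isomorphism.*

The proof uses torsion points on Raynaud's theta divisor, which are plentiful only because the curve at $x$ is defined over $\overline{\mathbb F}_p$. For larger fields, Saïdi and Tamagawa deduced the following (cf. [ST], Theorem 3.6), extending a result of Saïdi [S] on complete subvarieties.

**Theorem B.** *For any field $k$ of characteristic $p$, the group $\pi_1$ is non-constant on every positive-dimensional subvariety of $\mathcal M_g\times_{\mathbb F_p}k$.*

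Theorem B finds a point at which the group jumps, but does not allow that point to be prescribed. Fushimi [Fs] has announced refinements, among them the existence, through each closed point, of a saturated chain along which no specialisation homomorphism is an isomorphism. A positive answer to the following question is anticipated in [ST], §0.

**Question.** Does Theorem A hold when $x$ is not closed?

We show that it does, for all hyperbolic types and all $p$. Assume $2-2g-n<0$. Let $\mathcal M_{g,[n]}$ be the coarse moduli space over $\mathbb F_p$ of curves of genus $g$ with $n$ unordered punctures, and let $\pi_1^t(x)$ be the geometric tame fundamental group at $x$. Our main results are as follows (cf. Theorems 4.1 and 4.3).

**Theorem C.** *Let $x,y$ be **any** two distinct points of $\mathcal M_{g,[n]}$ with $x\in\overline{\{y\}}$. Then $\pi_1^t(y)$ and $\pi_1^t(x)$ are not isomorphic. In particular, $\mathrm{Sp}_{y,x}$ is not an isomorphism.*

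**Theorem D.** *For every profinite group $\Pi$, there are only finitely many points $x\in\mathcal M_{g,[n]}$, closed or not, with $\pi_1^t(x)\simeq\Pi$.*

Theorem C determines exactly which specialisation homomorphisms, in any smooth family of hyperbolic curves in characteristic $p$, are isomorphisms (Corollary 4.2). It implies Theorems A and B, and its proof uses neither. Theorem D restricted to closed points is Tamagawa's finiteness theorem [T2].

Tamagawa conjectures that the set in Theorem D has at most one element, and proved this in [T1] for closed points in genus $0$. See [HYZ] and [Y2] for this conjecture, its strengthenings, and the difficulties at non-closed points. We do not prove the conjecture: our method gives it only up to finite ambiguity.

The proof of Theorem C does not involve theta divisors. Suppose $n=0$, let $d$ be the transcendence degree of $\kappa(x)$, and let $X_0$ be the corresponding curve over $\overline{\kappa(x)}$. We single out certain first-order deformations of $X_0$, which we call *tame*, and establish three facts.

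1. Every $(d+1)$-dimensional space of first-order deformations contains a tame one.
2. A deformation of $X_0$ in a tame direction has an étale cover with bad reduction.
3. The tangent cone of $\overline{\{y\}}$ at $X_0$ contains a linear space of dimension $d+1$.

Several ingredients have precedents. The first fact is of Belyi type, and starts from the function $z^{q-1}$ familiar from Belyi's theorem in characteristic $p$. Correcting ramification by $p$-power terms is a device also used by Sugiyama and Yasuda [SY]. The second fact uses Harbater's formal patching, with local equations modelled on Abhyankar's trinomial covers. The resulting special fibres resemble those in Ihara's congruence relations [I]. The passage from proper to affine curves, and from Theorem C to Theorem D, follows [T2].

Tame classes are defined in §1 and constructed in §2. The covers are built in §3. The main theorems are stated in §4 and proved in §5.

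## §1. Tame Cohomology Classes

In §§1–3, $k$ is an algebraically closed field of characteristic $p>0$. Curves over $k$ are proper, smooth and connected, and their points are closed points.

Let $L$ be a line bundle on a curve $C$. A class $\xi\in H^1(C,L)$ is represented by a family $(\xi_P)_{P\in C}$ of rational sections of $L$, with $\xi_P$ regular at $P$ for almost all $P$. The other representatives are the families $(\xi_P+f+r_P)$, where $f$ is a rational section and $r_P$ is regular at $P$.

If $q$ is a power of $p$, the $q$-th power map $L\to L^q$ is additive and induces a map $\xi\mapsto\xi^q$ on $H^1$. For $q>1$, the bundle $L^q$ has a canonical connection $d$, for which $q$-th powers are horizontal.

**Definition 1.1.** Let $q>1$ be a power of $p$ and $\Sigma\subset C$ a finite set. We call $\xi\in H^1(C,L)$ **tame of level $q$ with polar set $\Sigma$** if there are a representative $(\xi_P)$ and a rational section $s$ of $L^q$ such that:

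(a) for $P\notin\Sigma$, the section $s-\xi_P^q$ is regular at $P$, and $ds$ does not vanish at $P$;

(b) for $P\in\Sigma$, the section $s-\xi_P^q$ has a pole at $P$ of order prime to $p$.

We say that $\xi$ is **tame along** a set $B$ if it is tame with a polar set containing $B$.

Any representative may be used: on passing to $(\xi_P+f+r_P)$, replace $s$ by $s+f^q$. Tameness is preserved by multiplication by $k^\times$.

**Lemma 1.2.** *Let $\xi$ be tame with polar set $\Sigma$, and let $\varphi:C'\to C$ be a finite, tamely ramified morphism with branch locus in $\Sigma$. Then $\varphi^*\xi$ is tame of the same level, with polar set $\varphi^{-1}(\Sigma)$.*

*Proof.* Use $\varphi^*s$. The morphism is étale outside $\Sigma$, and above $\Sigma$ it multiplies pole orders by integers prime to $p$. $\square$

**Definition 1.3.** Let $Q\ge1$ be a power of $p$, and let $\sigma:L'^{\,Q}\to L$ be a non-zero homomorphism of line bundles on $C$. We call
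$$H^1(C,L')\to H^1(C,L),\qquad \xi'\mapsto\sigma\,\xi'^{\,Q},$$
an **elementary map** of level $Q$. Its **support** is the zero set of $\sigma$.

A composite of elementary maps is elementary, and its support is the union of the supports.

**Lemma 1.4.** *Suppose that an elementary map of level $Q$ sends $\xi'$ to a tame class of level $q$ whose polar set $\Sigma$ contains the support. Then $\xi'$ is tame of level $Qq$ with polar set $\Sigma$.*

*Proof.* Choose $s$ for the representative $(\sigma\xi_P'^{\,Q})$, and put $s'=s/\sigma^q$. Then
$$s'-\xi_P'^{\,Qq}=\bigl(s-(\sigma\xi_P'^{\,Q})^q\bigr)/\sigma^q,\qquad ds'=ds/\sigma^q .$$
Outside $\Sigma$, the section $\sigma$ is invertible. At a point of $\Sigma$, division by $\sigma^q$ raises the pole order by a multiple of $q$. $\square$

We write $\Omega$ and $\mathcal T$ for the cotangent and tangent sheaves of a curve.

**Lemma 1.5.** *Let $C$ have genus $\ge2$, and let $\xi_1,\dots,\xi_r\in H^1(C,\mathcal T)$ be linearly independent. Let $L$ be any line bundle and $c_1,\dots,c_r\in H^1(C,L)$. For every sufficiently large power $Q$ of $p$, there is an elementary map of level $Q$ sending $\xi_i$ to $c_i$ for all $i$.*

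*Proof.* Let $F$ be the absolute Frobenius. There is an exact sequence
$$0\to\mathcal T^{p^b}\to F_*\mathcal T^{p^{b+1}}\xrightarrow{\,d\,}F_*(\mathcal T^{p^{b+1}}\otimes\Omega).$$
The last term has no global sections, for degree reasons. So the $p$-th power map is injective on $H^1(C,\mathcal T^{p^b})$ for every $b\ge0$. Hence the classes $\xi_i^Q$ are linearly independent for every $Q=p^b$.

Let $0\to\mathcal T\to E\to\mathcal O^r\to0$ be the extension defined by the $\xi_i$. Then $F^{b*}E$ is the extension of $\mathcal O^r$ by $\mathcal T^Q$ defined by the $\xi_i^Q$.

We claim that every non-zero subsheaf $E'\subset F^{b*}E$ has negative degree. The sheaf $E'\cap\mathcal T^Q$ is zero or of negative degree. The image of $E'$ in $\mathcal O^r$ has degree $\le0$, with equality only if it is a trivial bundle. So if $\deg E'\ge0$, then $E'$ maps isomorphically onto a non-zero trivial subbundle of $\mathcal O^r$. This gives a linear relation among the $\xi_i^Q$, which is impossible.

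By Langer's theorem ([L], Theorem 2.7), there is a $b_0$ such that the Harder–Narasimhan quotients of $F^{b_0*}E$ are strongly semistable. Therefore
$$\mu_{\max}(F^{b*}E)=p^{b-b_0}\mu_{\max}(F^{b_0*}E)\longrightarrow-\infty .$$
Put $N=\Omega\otimes L^{-1}$. For large $b$ we get $H^0(C,F^{b*}E\otimes N)=0$, so the connecting map
$$H^0(C,N)^r\to H^1(C,\mathcal T^Q\otimes N),\qquad(\eta_i)\mapsto\sum\eta_i\xi_i^Q,$$
is injective. Its Serre dual
$$\operatorname{Hom}(\mathcal T^Q,L)\to H^1(C,L)^r,\qquad\sigma\mapsto(\sigma\xi_i^Q)_i,$$
is therefore surjective. For large $Q$ this map also has a non-zero kernel, so $(c_i)$ has a non-zero preimage. $\square$

## §2. Existence of Tame Classes

In this section $k$ has **finite transcendence degree $d$** over $\mathbb F_p$. Our goal is the following.

**Theorem 2.1.** *Let $X_0$ be a curve of genus $\ge2$ over $k$. Every $(d+1)$-dimensional subspace of $H^1(X_0,\mathcal T)$ contains tame classes of arbitrarily large level.*

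Most of the work takes place on $\mathbb P^1$, with coordinate $z$. Let $k_0=\overline{\mathbb F}_p\subset k$. Choose a transcendence basis $\theta=(\theta_1,\dots,\theta_d)$, and let $K$ be the perfect closure of $k_0(\theta)$. The extension $k/K$ is Galois, and $K$ does not change if $\theta$ is replaced by a $p$-power root of itself.

For $n\ge1$, put $H_n=H^1(\mathbb P^1,\mathcal O(-(n+1)\infty))$. We identify $H_n$ with $k^n$: the column vector $c$ corresponds to the class represented by
$$c(z)=c_1z^{-1}+\dots+c_nz^{-n}$$
at $\infty$, and by $0$ elsewhere. We write $c^{(Q)}$ for the entrywise $Q$-th power.

A non-zero polynomial $\sigma$ of degree $\le Q(n'+1)-(n+1)$ defines an elementary map $H_{n'}\to H_n$. It sends $c$ to the vector of coefficients of $z^{-1},\dots,z^{-n}$ in $\sigma(z)c(z)^Q$. Its support consists of the roots of $\sigma$ and possibly $\infty$.

**Proposition 2.2.** *For every finite set $B\subset\mathbb P^1(k)$, some element of $H_{d+1}$ is tame along $B$.*

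We need three lemmas. In the first, it is essential that $Q$ and $\Gamma$ do not depend on the $a_i$ or the $\lambda_i$.

**Lemma 2.3.** *Let $M$ be a non-zero $n\times n'$ matrix over $k_0[T_1,\dots,T_r]$, where $r\ge0$. There are a power $Q>1$ of $p$ and a finite set $\Gamma\subset\mathbb P^1(k_0)$ with the following property. For all integers $0=a_0<a_1<\dots<a_r$ and all $\lambda_1,\dots,\lambda_r\in k$, the map*
$$H_{n'}\to H_n,\qquad c\mapsto M\bigl(\lambda_1^{Q^{a_1}},\dots,\lambda_r^{Q^{a_r}}\bigr)\,c^{(Q^{a_r+1})},$$
*is elementary, with support in $\Gamma\cup\{\lambda_1,\dots,\lambda_r\}$.*

*Proof.* We use two kinds of elementary maps.

First, let $C=(C_{ij})$ be a non-zero $n\times n'$ matrix over $k_0$, and let $Q\ge n$ be a power of $p$. The exponents $jQ-i$ are distinct and lie between $0$ and $Q(n'+1)-(n+1)$. The polynomial $\sigma=\sum C_{ij}z^{jQ-i}$ defines the map $c\mapsto Cc^{(Q)}$. This map is therefore elementary, with support in $\mathbb P^1(k_0)$.

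Second, let $e$ be a power of $p$. Multiplication by
$$(z-\lambda)^{e-1}=\sum_{l=0}^{e-1}\lambda^lz^{e-1-l}$$
is an elementary map $H_{en}\to H_{en-e+1}$ of level $1$, with support in $\{\lambda\}$. Its matrix is $J(\lambda)$, where $J(T)$ has entries in $\mathbb F_p[T]$ and
$$(J(T)c)_{e(j-1)+1}=\sum_{l=0}^{e-1}T^lc_{ej-l}\qquad(1\le j\le n).$$

Now write $M=\sum_{l<e}T_1^lM_l$, with $e$ large and $M_l$ a matrix over $k_0[T_2,\dots,T_r]$. Let $M'$ be the matrix whose row number $ej-l$ is row number $j$ of $M_l$. Then $M=C_0J(T_1)M'$, where $C_0$ selects the rows numbered $e(j-1)+1$. By induction,
$$M=C_0J_1(T_1)C_1\cdots J_r(T_r)C_r,$$
where the $C_i$ are non-zero matrices over $k_0$ and the $J_i$ are of the second kind.

Choose $Q$ larger than all the matrix sizes, and such that every $C_i$ has entries in $\mathbb F_Q$. Write $\Phi$ for $c\mapsto c^{(Q)}$ on any of the spaces involved. The maps $\Phi$ and $C_i\Phi$ are of the first kind. Let $\Gamma$ be the union of their supports. Since $\Phi C_i=C_i\Phi$ and $\Phi J_i(\lambda)=J_i(\lambda^Q)\Phi$, the map in the statement equals
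$$C_0\Phi^{a_1}\circ J_1(\lambda_1)\circ C_1\Phi^{a_2-a_1}\circ J_2(\lambda_2)\circ\cdots\circ J_r(\lambda_r)\circ C_r\Phi .$$
All the exponents of $\Phi$ are positive, and the lemma follows. $\square$

The next lemma adds any point to a polar set, at the cost of one new entry whose value we do not control.

**Lemma 2.4.** *Let $c\in H_n$ be tame along $B$, let $e>n$ be a power of $p$, and let $\lambda\in k$. There is a $\gamma\in k$ such that the element $c'\in H_{n+e}$ given by $c'(z)=z^{-e}(\gamma+c(z))$ is tame along $B\cup\{\lambda\}$.*

*Proof.* The polynomial $\sigma=(z-\lambda)^e$ defines an elementary map $H_{n+e}\to H_n$ of level $1$ with support $\{\lambda\}$. For any $\gamma$ we have
$$\sigma\,c'(z)=\gamma+c(z)-\rho,\qquad\rho=\lambda^ez^{-e}(\gamma+c(z)).$$
Here $\rho$ is regular at $\infty$ as a section of $\mathcal O(-(n+1)\infty)$. So $c'$ maps to $c$. If $\lambda$ lies in the polar set of $c$, Lemma 1.4 finishes the proof.

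Otherwise, let $q$ be the level of $c$, and choose $s$ as in Definition 1.1 for the representative $c(z)$. The function $s$ is regular and unramified at $\lambda$. Define $\gamma$ by $\gamma^q=-s(\lambda)$, and put $s'=(s+\gamma^q)/\sigma^q$.

Then $s'$ has a pole of order $eq-1$ at $\lambda$. At every other finite point it satisfies the same condition, (a) or (b), as $s$. This also holds at $\infty$, since
$$s'-c'(z)^q=(s-c(z)^q+\rho^q)/\sigma^q$$
and $\sigma$ is an isomorphism of line bundles there. $\square$

**Lemma 2.5.** *(i) Let $B\subset k\setminus k_0$ be finite, and let $q>1$ be a power of $p$. Put $\Delta=z\prod_{b\in B}(z-b)$ and $n=\deg\Delta$. Put*
$$\omega_0=-1,\qquad\omega_b=\frac{b^{1/q}}{b-b^{1/q}}\quad(b\in B).$$
*Then the vector $c\in H_n$ with entries*
$$c_i=\sum_{b\in B\cup\{0\}}\frac{\omega_b\,b^{i-1}}{\Delta'(b)}\qquad(\text{where }0^0=1)$$
*is tame with polar set $B\cup\mathbb P^1(\mathbb F_q)$.*

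*(ii) For every finite set $B'\subset\mathbb P^1(k)$, there is a finite, tamely ramified morphism $\psi:\mathbb P^1\to\mathbb P^1$ defined over $K$ such that $\psi(B')$ and the branch locus of $\psi$ lie in $\mathbb P^1(K)$.*

*Proof.* Take $B$ and $q$ as in (i). The function $w=1/(z^{q-1}-1)$ has simple poles at $\mathbb F_q^\times$. It has ramification index $q-1$ at $0$ and $\infty$, and is unramified elsewhere. Moreover $w(\infty)=0$, and $w(b)=\omega_b^q$ for $b\in B\cup\{0\}$.

Let $G$ be a product of distinct factors $z-a$ with $a\in\mathbb F_q^\times$. Put
$$U=\frac G\Delta,\qquad h=\sum_{b\in B\cup\{0\}}\frac{\omega_b\,G(b)}{\Delta'(b)(z-b)},\qquad s=U^qw-h^q .$$
On the affine line, $s$ behaves as follows.

- At $b\in B\cup\{0\}$, the function $h-\omega_bU$ is regular. Hence $s-U^q(w-w(b))$ is regular. So $s$ has a pole of order $q-1$ if $b\ne0$, and of order $1$ if $b=0$.
- At $a\in\mathbb F_q^\times$, the function $s$ has a simple pole if $G(a)\neq0$. If $G(a)=0$, then $s$ is regular and $s-s(a)$ has order $q-1$.
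- At all other finite points, $s$ is regular and $ds=U^q\,dw$ does not vanish.

For (i), take $G=1$. Then $h\equiv c(z)$ modulo $z^{-n-1}$ at $\infty$. The function $s-(-h)^q=U^qw$ has order $(n+1)q-1$ at $\infty$, so it has a simple pole there as a section of $\mathcal O(-(n+1)\infty)^q$. Thus $-c$, and hence $c$, is tame with the stated polar set.

For (ii), let $B$ be the set of all $K$-conjugates of points of $B'\setminus\mathbb P^1(k_0)$. Take $q>n$ and $\deg G=n$, and put $\psi=s$. This function is invariant under $\operatorname{Gal}(k/K)$. It has a zero of order $q-1$ at $\infty$, because $U$ is a unit and $h$ vanishes there. So all its ramification indices are $1$ or $q-1$, and its ramification points lie in $B\cup\mathbb P^1(\mathbb F_q)$. Finally, $\psi(B)\subset\{\infty\}$ and $\psi(\mathbb P^1(k_0))\subset\mathbb P^1(K)$. $\square$

*Proof of Proposition 2.2.*

**Step 1: the case $B\subset\mathbb P^1(K)$.** After replacing $\theta$ by a $p$-power root, we may assume $B\subset\mathbb P^1(\mathbb F(\theta))$ for some finite field $\mathbb F$. Write each $b\in B\setminus\mathbb P^1(k_0)$ as $f_b(\theta)$, with $f_b$ a non-constant rational function over $\mathbb F$. Whenever $\mathbb F_q\supset\mathbb F$, we have $b^{1/q}=f_b(\theta^{1/q})$.

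Apply Lemma 2.5(i) to $B\setminus\mathbb P^1(k_0)$. The entries of the resulting vector are the values at $(\theta^{1/q},\theta)$ of rational functions in $2d$ variables $(T',T)$, and these functions do not depend on $q$. They have a common denominator which is a product of non-zero polynomials in $T$ alone, non-zero polynomials in $T'$ alone, and the numerators of the $f_b(T)-f_b(T')$. None of these factors vanishes at $(\theta^{1/q},\theta)$.

Clearing this denominator gives a vector $v$ over $\mathbb F[T',T]$, independent of $q$, such that $v(\theta^{1/q},\theta)$ is tame along $B\cup\mathbb P^1(\mathbb F_q)$ whenever $\mathbb F_q\supset\mathbb F$.

Next let $\tau_1,\dots,\tau_d\in k$ be arbitrary. Apply Lemma 2.4 to these points in turn, each time with the smallest allowed $e$. We obtain a vector whose entries are those of $v(\theta^{1/q},\theta)$, certain elements $\gamma_1,\dots,\gamma_d\in k$, and zeros. The positions of these entries depend neither on $q$ nor on $\tau$.

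Hence there is a single matrix $M$ over $\mathbb F[T',T]$, with $d+1$ columns, that has the following property. For every $q$ with $\mathbb F_q\supset\mathbb F$ and every $\tau\in k^d$, there is a $\gamma\in k^d$ such that
$$M(\theta^{1/q},\theta)\cdot{}^t(1,\gamma_1,\dots,\gamma_d)\ \text{ is tame along }\ B\cup\mathbb P^1(\mathbb F_q)\cup\{\tau_1,\dots,\tau_d\}.\tag{$*$}$$
The matrix $M$ is non-zero. This is clear if $d>0$, and if $d=0$ we may take $M=v=(-1)$.

Let $Q$ and $\Gamma$ be given by Lemma 2.3 for $M$, with $r=2d$. Only now do we choose $q$ and $\tau$. Take $a>d$ such that $q=Q^a$ satisfies $\mathbb F\subset\mathbb F_q$ and $\Gamma\subset\mathbb P^1(\mathbb F_q)$. For $1\le j\le d$, put
$$\tau_j=\theta_j^{1/Q^{a+j}},\qquad\lambda_j=\lambda_{d+j}=\tau_j,\qquad a_j=j,\qquad a_{d+j}=a+j .$$
Then $\lambda_j^{Q^{a_j}}=\theta_j^{1/q}$ and $\lambda_{d+j}^{Q^{a_{d+j}}}=\theta_j$.

Since $k$ is perfect, Lemma 2.3 shows that the vector in $(*)$ is the image of an element of $H_{d+1}$ under an elementary map with support in $\mathbb P^1(\mathbb F_q)\cup\{\tau_1,\dots,\tau_d\}$. By Lemma 1.4, that element is tame along $B$.

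**Step 2: the general case.** Choose $\psi$ for $B$ as in Lemma 2.5(ii). Identify $\psi^*\mathcal O(-(d+2)\infty)$ with $\mathcal O(-(n+1)\infty)$ over $K$, where $n+1=(d+2)\deg\psi$. Then $\psi^*:H_{d+1}\to H_n$ is given by a matrix over $K$.

This matrix is non-zero. Indeed, for an effective divisor $A$ of degree $d+2$, the map $\psi^*$ is the injection $H^0(\mathcal O_A)/k\to H^0(\mathcal O_{\psi^*A})/k$. After replacing $\theta$ by a $p$-power root, the matrix is therefore a non-zero scalar multiple of $M(\theta)$, for some non-zero matrix $M$ over $k_0[T_1,\dots,T_d]$.

Apply Lemma 2.3 with $a_j=j$ and $\lambda_j=\theta_j^{1/Q^j}$. It shows that
$$c\mapsto\psi^*\bigl(c^{(Q^{d+1})}\bigr)$$
is elementary, with a support $\Gamma'\subset\mathbb P^1(K)$.

The union of $\psi(B\cup\Gamma')$ and the branch locus of $\psi$ lies in $\mathbb P^1(K)$. By Step 1, some element of $H_{d+1}$ is tame along this union. Write that element as $c^{(Q^{d+1})}$. Its pull-back by $\psi$ is tame along $B\cup\Gamma'$ by Lemma 1.2. So $c$ is tame along $B$ by Lemma 1.4. $\square$

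*Proof of Theorem 2.1.* Every curve over an algebraically closed field admits a finite, tamely ramified morphism to $\mathbb P^1$ ([SY], Theorem 1.1; the case $p\ne2$ is due to Fulton [Fu]). Let $\varphi:X_0\to\mathbb P^1$ be one.

Let $\xi_1,\dots,\xi_{d+1}$ be a basis of the given subspace. By Lemma 1.5, there is an elementary map of arbitrarily large level $Q$ that sends the $\xi_i$ to the pull-backs by $\varphi$ of the standard basis of $H_{d+1}$. Let $B$ be the union of the branch locus of $\varphi$ and the image under $\varphi$ of the support of this map.

By Proposition 2.2, some $c\in H_{d+1}$ is tame along $B$. The class $\xi=\sum c_i^{1/Q}\xi_i$ maps to $\varphi^*c$. By Lemmas 1.2 and 1.4, $\xi$ is tame of level greater than $Q$. $\square$

## §3. Étale Covers with Bad Reduction

Here $k$ may have any transcendence degree. Put $R=k[[t]]$, and let $X$ be a proper and smooth $R$-curve with special fibre $X_0$ of genus $\ge2$.

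Let $m\ge1$ and $\xi\in H^1(X_0,\mathcal T)$. We say that $X$ has **leading term $t^m\xi$** if $X\otimes R/t^{m+1}$ is obtained, by the substitution $\epsilon\mapsto t^m$, from the deformation of $X_0$ over $k[\epsilon]/\epsilon^2$ with class $\xi$. Sign conventions play no role, since $-\xi$ is tame whenever $\xi$ is.

**Theorem 3.1.** *Suppose that $X$ has leading term $t^m\xi$, where $\xi$ is tame of level $q\ge m+2$. Then $\mathrm{Sp}:\pi_1(X_{\bar\eta})\to\pi_1(X_0)$ is not an isomorphism.*

*Proof.* The polar set $\Sigma$ is non-empty, since otherwise $ds$ would trivialise $\mathcal T^q\otimes\Omega$. So $U=X_0\setminus\Sigma=\operatorname{Spec}A$ is affine. Choose the representative of $\xi$ with $\xi_P=0$ for $P\in U$. Then $s$ is regular on $U$, and $ds$ has no zero on $U$.

For $P\in\Sigma$, fix a local parameter $z$, and put $\Lambda_P=k((z))[[t]]$. As $z$ is a $p$-basis, $k[[z]]$ and $k((z))$ are formally étale over $k[z]$, and $k((z))$ is formally étale over $A$. We use this to extend homomorphisms to completions. It also shows that an $R$-homomorphism from $\Lambda_P$ or $\widehat{\mathcal O}_{X,P}$ to a $t$-adically complete $R$-algebra is determined by its reduction modulo $t$ and its value on one lift of $z$.

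By smoothness, a trivialisation of $X$ over $U$ modulo $t^{m+1}$ lifts to all orders. The hypothesis on $X$ therefore gives the following description. The formal completion of $X$ along $U$ is $\operatorname{Spf}A[[t]]$, with the obvious maps $A[[t]]\to\Lambda_P$. For $P\in\Sigma$,
$$\widehat{\mathcal O}_{X,P}=R[[Z]]\subset\Lambda_P,\qquad Z\equiv z-t^m\xi_P(z)\pmod{t^{m+1}} .$$
We construct covers of these pieces and glue them.

**Step 1: a deformation of Frobenius over $U$.** The formula $\delta(f)=\langle s,(df)^q\rangle^{1/q}$ defines a $k$-derivation $\delta:A\to A^{1/q}$. By smoothness, there is an $R$-homomorphism
$$\iota:A[[t]]\to A^{1/q}[[t]],\qquad\iota(f)\equiv f+t^m\delta(f)\pmod{t^{m+1}}\quad(f\in A).$$
It is finite and flat of degree $q$.

Let $z$ be a local parameter at a point of $U$, and put $u=z^{1/q}$. Since $ds$ does not vanish there, $d\delta(z)/du$ is a unit. So $d\iota(z)/du$ is $t^m$ times a unit. Hence $t^m$ annihilates the module of relative differentials of $\iota$.

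Now let $P\in\Sigma$, and again put $u=z^{1/q}$. The series $\alpha(u)=\delta(z)-\xi_P(z)\in k((u))$ has a pole of order $e=e_P$ prime to $p$, by Definition 1.1(b). The base change of $\iota$ to $\Lambda_P$ is the algebra $k((u))[[t]]$, in which
$$Z=u^q+t^m\alpha(u)+t^{m+1}\beta$$
for some $\beta\in k((u))[[t]]$.

We remove $\beta$ by a change of coordinate. The equation $Z=(u+th)^q+t^m\alpha(u+th)$ is equivalent to
$$\alpha'(u)h+t^{q-m-1}h^q+\sum_{i\ge2}t^{i-1}\alpha^{[i]}(u)h^i=\beta,$$
where the $\alpha^{[i]}$ are the Hasse derivatives. Since $\alpha'\ne0$ and $q-m-1\ge1$, successive approximation gives a solution $h\in k((u))[[t]]$. Our $\Lambda_P$-algebra is thus isomorphic to
$$k((u))[[t]],\qquad Z=u^q+t^m\alpha(u).\tag{1}$$

**Step 2: a node above $P\in\Sigma$.** Put $N=\prod_{P\in\Sigma}e_P$ and $R'=k[[\varpi]]$, where $\varpi^N=t$. Put $\Lambda'_P=\Lambda_P\otimes_RR'$. Write $\alpha=u^{-e}\alpha_0(u)$ with $\alpha_0\in k[[u]]^\times$, and set $\varepsilon=\varpi^{mN/e}$, so that $\varepsilon^e=t^m$. Consider the $R'[[Z]]$-algebra
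$$\mathcal B_P=R'[[u,v]]/(uv-\varepsilon),\qquad Z=u^q+v^e\alpha_0(u).$$
It is finite, since $\mathcal B_P/(\varpi,Z)$ has finite length. It is flat, since $\mathcal B_P$ is Cohen–Macaulay of dimension $2$.

Its module of relative differentials has generators $du,dv$ and relations
$$v\,du+u\,dv=0,\qquad v^e\alpha_0'\,du+ev^{e-1}\alpha_0\,dv=0 .$$
The determinant of these relations is $v^e(e\alpha_0-u\alpha_0')$. This is $v^e$ times a unit, so it divides $t^m=u^ev^e$. Hence $t^m$ annihilates the relative differentials.

The algebra $\mathcal B_P\otimes_{R'[[Z]]}\Lambda'_P$ reduces modulo $\varpi$ to $k((u))\times k((v))$, with $z=(u^q,\alpha_0(0)v^e)$. It is therefore a product of two factors. In the first factor $v=\varepsilon/u$, so this factor is the algebra (1) tensored with $R'$. The second factor is étale over $\Lambda'_P$, and so is isomorphic to $k((z^{1/e}))[[\varpi]]$.

**Step 3: a cover of $U$ matching the second factors.** The maximal prime-to-$p$ quotient of $\pi_1(X_0\setminus\{P\})$ is free on generators $a_i,b_i$, with inertia at $P$ generated by $\prod[a_i,b_i]$ ([SGA1], Exposé XIII, Corollaire 2.12). Send $a_1,b_1$ to the standard generators of the group of upper unitriangular $3\times3$ matrices over $\mathbb Z/e_P$, and send the other generators to $1$.

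This defines a cover $W_P\to X_0$, étale outside $P$, with $e_P^2$ points above $P$, each of ramification index $e_P$. Let $W$ be the disjoint union, over all $P\in\Sigma$, of $N^2/e_P^2$ copies of $W_P$.

Let $\mathcal A$ be the product of the constant deformation of $W|_U$ over $A[[\varpi]]$ and $N^2$ copies of $A^{1/q}[[\varpi]]$, the latter regarded as algebras through $\iota$. For each $P\in\Sigma$, the base change of $\mathcal A$ to $\Lambda'_P$ is a product of:

- $N^2$ copies of the algebra (1) tensored with $R'$;
- $N^2$ copies of $k((z^{1/e_P}))[[\varpi]]$;
- some number $r_P$ of copies of $\Lambda'_P$.

By Step 2, this is also the base change of $\mathcal B_P^{N^2}\times R'[[Z]]^{r_P}$.

**Step 4: patching.** By formal patching (cf. [HS], §1), finite flat algebras over $A[[\varpi]]$ and over the rings $\widehat{\mathcal O}_{X_{R'},P}$, together with isomorphisms between their base changes to the $\Lambda'_P$, come from a finite flat cover of $X_{R'}$. Let $Y\to X_{R'}$ be the cover obtained from Step 3.

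Its relative differentials are annihilated by $t^m$, so it is étale on the generic fibre. Its special fibre is reduced, and has nodes above $\Sigma$.

Suppose that $\mathrm{Sp}$ is an isomorphism. Then there is a finite étale cover $Y'\to X$ with $Y'_{\bar\eta}\simeq Y_{\bar\eta}$ over $X_{\bar\eta}$. This isomorphism is defined over a finite extension of $k((\varpi))$, with valuation ring $R''$ say.

Both $Y_{R''}$ and $Y'_{R''}$ are flat over $R''$, with smooth generic fibre and reduced special fibre. So both are normal. Each is then the normalisation of $X_{R''}$ in their common generic fibre, and they are isomorphic. But the special fibre of $Y'$ is smooth and that of $Y$ is not. This is a contradiction. $\square$

## §4. Curves with a Given Fundamental Group

We now state the main results. Fix $(g,n)$ with $2-2g-n<0$, and put $\mathcal M=\mathcal M_{g,[n]}$. A **curve of type $(g,n)$** over a scheme $S$ is a pair $(X,D)$, where $X$ is a proper and smooth $S$-curve of genus $g$ and $D$ is a relatively étale divisor of degree $n$.

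We use the following standard facts. The group $\pi_1^t(x)$ is finitely generated and does not depend on the geometric point chosen above $x$. Specialisation homomorphisms are surjective ([SGA1], Exposés X and XIII). A surjective endomorphism of a finitely generated profinite group is an isomorphism, and two such groups with the same finite quotients are isomorphic ([FJ], §16.10). In particular, a specialisation homomorphism is an isomorphism if and only if its source and target are abstractly isomorphic.

**Theorem 4.1.** *Let $x\ne y$ be points of $\mathcal M$ with $x\in\overline{\{y\}}$. Then $\pi_1^t(x)\not\simeq\pi_1^t(y)$.*

In view of the facts just recalled, this has the following immediate consequence.

**Corollary 4.2.** *Let $(X,D)$ be a curve of type $(g,n)$ over an $\mathbb F_p$-scheme $S$, and let $s,s'\in S$ with $s\in\overline{\{s'\}}$. The specialisation homomorphism*
$$\pi_1^t(X_{\bar s'}\setminus D_{\bar s'})\to\pi_1^t(X_{\bar s}\setminus D_{\bar s})$$
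*is an isomorphism if and only if $s$ and $s'$ have the same image in $\mathcal M$.*

The next statement is a more precise form of Theorem D.

**Theorem 4.3.** *Let $x\in\mathcal M$. There are finitely many finite groups $G_1,\dots,G_r$ such that*
$$\mathcal Z=\{y\in\mathcal M:\text{ no }G_i\text{ is a quotient of }\pi_1^t(y)\}$$
*is closed, and every $x'\in\mathcal M$ with $\pi_1^t(x')\simeq\pi_1^t(x)$ is the generic point of an irreducible component of $\mathcal Z$. In particular, there are only finitely many such $x'$.*

Thus every irreducible closed subset of $\mathcal M$ is a component of a locus defined by the absence of finitely many Galois groups.

**Corollary 4.4.** *Let $k$ be any algebraically closed field of characteristic $p$, and let $\Pi$ be a profinite group. The smooth hyperbolic curves over $k$ with tame fundamental group isomorphic to $\Pi$ form finitely many isomorphism classes of schemes.*

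*Remark 4.5.* (i) In Corollary 4.4 one cannot use isomorphisms of $k$-schemes in general, because all conjugates of a curve under $\operatorname{Aut}(k)$ have the same fundamental group.

(ii) Let $k$ be a field of characteristic $p$ and $\mathcal S\subset\mathcal M\times_{\mathbb F_p}k$ a subvariety of positive dimension. Some regular function on an affine open subset of $\mathcal M$ defines a dominant map from an open subset of $\mathcal S$ to $\mathbb A^1_k$. So the image of $\mathcal S$ in $\mathcal M$ is infinite. Theorem 4.3 therefore recovers Theorem B and its tame version.

(iii) The covers of §3 have bad reduction. We do not claim that a prescribed specialisation is detected by the $p$-rank of a prime-to-$p$ cover, as happens for the specialisation produced in [ST], Theorem 3.10.

(iv) By Yang's theorem [Y1], the admissible fundamental group of a pointed stable curve in characteristic $p$ determines its dual semi-graph and the tame fundamental groups of its punctured components. By Theorem 4.3, it therefore determines the moduli points of those components up to finitely many possibilities.

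## §5. Proof of the Main Theorems

Fix a smooth $\mathbb F_p$-scheme $\mathcal N$ of finite type with a surjective étale morphism to the moduli stack of curves of type $(g,n)$. The induced map $\mathcal N\to\mathcal M$ is open and surjective, and generisations lift along it.

The closure of $y$ may be singular at $x$, so we work with its tangent cone.

**Lemma 5.1.** *Let $S\subset\mathcal N$ be an integral closed subscheme of dimension $d+1$. Let $x\in S$ have residue field $\kappa$ of transcendence degree $d$. Put $k=\bar\kappa$, and let $\bar x\in S_k(k)$ be the point defined by $x$. Then the tangent cone $\mathcal C$ of $S_k$ at $\bar x$ contains a linear subspace of $T_{\bar x}\mathcal N_k$ of dimension $d+1$.*

*Proof.* Let $\mathfrak m$ be the maximal ideal of $\mathcal O_{\mathcal N,x}$. Since $\kappa/\mathbb F_p$ is separable, the sequence
$$0\to\mathfrak m/\mathfrak m^2\to\Omega_{\mathcal N/\mathbb F_p}\otimes\kappa\to\Omega_{\kappa/\mathbb F_p}\to0$$
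is exact. Its dual gives a surjection
$$\rho:T_{\bar x}\mathcal N_k\to\operatorname{Hom}_\kappa(\mathfrak m/\mathfrak m^2,k)$$
with kernel of dimension $d$.

The local homomorphism $\mathcal O_{S,x}\to\mathcal O_{S_k,\bar x}$ induces a map of associated graded rings. Hence $\rho$ maps $\mathcal C$ into the base change to $k$ of the tangent cone of $\mathcal O_{S,x}$. As $\dim\mathcal O_{S,x}=1$, the latter cone is set-theoretically a finite union of lines.

So $\mathcal C$ lies set-theoretically in a finite union of linear subspaces of dimension $d+1$. Since $\dim\mathcal C=d+1$, it contains one of them. $\square$

**Lemma 5.2.** *In the situation of Lemma 5.1, let $\mathfrak n$ be the maximal ideal of $\mathcal O_{S_k,\bar x}$. There is an integer $m_0$ with the following property. For every $\xi\in\mathcal C(k)$, there are an integer $1\le m\le m_0$ and a local $k$-homomorphism $\nu:\mathcal O_{S_k,\bar x}\to k[[t]]$ such that*
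$$\nu(f)\equiv\xi(f)\,t^m\pmod{t^{m+1}}\qquad(f\in\mathfrak n).$$

*Proof.* For $\xi=0$, take the constant arc. For the other $\xi$, let $S'$ be the blow-up of $S_k$ at $\bar x$. It has pure dimension $d+1$, and its exceptional divisor is $E=\mathbb P(\mathcal C)$.

We can cover $E$ by finitely many affine open subsets of $S'$, each carrying a quasi-finite morphism $(f_0,\dots,f_d)$ to $\mathbb A^{d+1}_k$ in which $f_0\in\mathfrak n$ is an equation for $E$. To do so, lift a system of parameters at a closed point of $E$ and use the openness of the quasi-finite locus. Let $m_0$ bound the lengths of the fibres of these finitely many morphisms.

Let $o=[\xi]\in E$, and choose one of these charts containing $o$. The quotient of $\widehat{\mathcal O}_{S',o}$ by the elements $f_i-f_i(o)$, $1\le i\le d$, has dimension $1$, with parameter $f_0$. Let $\mathcal O'$ be a one-dimensional integral quotient of it. The normalisation of $\mathcal O'$ is $k[[t]]$, which defines $\nu$, and
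$$m=\operatorname{ord}_t\nu(f_0)=\operatorname{length}(\mathcal O'/f_0)\le m_0 .$$
For $f\in\mathfrak n$, the function $f/f_0$ is regular at $o$, with value $\xi(f)/\xi(f_0)$. Rescaling $t$ so that $\nu(f_0)\equiv\xi(f_0)t^m\pmod{t^{m+1}}$ finishes the proof. $\square$

*Proof of Theorem 4.1.* **The case $n=0$.** Lift $x$ and $y$ to distinct points of $\mathcal N$, denoted by the same letters, with $x\in\overline{\{y\}}$. Let $d$ be the transcendence degree of $\kappa(x)$. Choose an integral closed subscheme $S\subset\overline{\{y\}}$ of dimension $d+1$ containing $x$.

Put $k=\overline{\kappa(x)}$, and let $X_0$ be the curve over $k$ at $\bar x$. The Kodaira–Spencer map identifies $T_{\bar x}\mathcal N_k$ with $H^1(X_0,\mathcal T)$. Take a $(d+1)$-dimensional subspace $V\subset\mathcal C$ as in Lemma 5.1, and $m_0$ as in Lemma 5.2.

By Theorem 2.1, $V$ contains a tame class $\xi$ of level at least $m_0+2$. Lemma 5.2 gives a morphism $\operatorname{Spec}k[[t]]\to S_k$ along which the universal curve has leading term $t^m\xi$, with $m\le m_0$.

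Let $y'\in S$ be the image of the generic point of $\operatorname{Spec}k[[t]]$. We have surjections
$$\pi_1(y)\twoheadrightarrow\pi_1(y')\twoheadrightarrow\pi_1(x),$$
and the second is not injective by Theorem 3.1. Since the groups are finitely generated, $\pi_1(y)\not\simeq\pi_1(x)$.

**The case $n>0$** (cf. [T2], §8). Choose a curve $(X,D)$ of type $(g,n)$ over a complete discrete valuation ring with algebraically closed residue field, whose generic and special fibres have moduli points $y$ and $x$. Suppose $\pi_1^t(y)\simeq\pi_1^t(x)$. Then the tame specialisation homomorphism of $(X,D)$ is an isomorphism.

Let $\ell\ge5$ be a prime different from $p$. The topological fundamental group of type $(g,n)$ is free, hence residually an $\ell$-group, and the loops around the punctures are non-trivial in it. So the special fibre has a connected Galois cover of $\ell$-power degree, ramified exactly at the punctures. This cover has genus $g'\ge2$ by the Riemann–Hurwitz formula. It lifts to a tame Galois cover $X'\to X$, with $X'$ proper and smooth.

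An étale cover of $X'_{\bar\eta}$ is a tame cover of $(X,D)_{\bar\eta}$, so it extends to a tame cover of $(X,D)$ dominating $X'$. This extension is étale over $X'$, because ramification indices are constant along the components of $D$. So the specialisation homomorphism of the proper curve $X'$ is an isomorphism. By the case $n=0$, the two fibres of $X'$ have the same moduli point $x'\in\mathcal M_{g'}$.

Write $d(\cdot)$ for the transcendence degree of the residue field of a moduli point. It is the least transcendence degree of an algebraically closed field of definition of the corresponding curve.

Tame covers descend to any algebraically closed field of definition of their base, so $d(x')\le d(x)$. The automorphisms of $X'_{\bar\eta}$ descend to any algebraically closed field of definition of $X'_{\bar\eta}$, and $(X,D)_{\bar\eta}$ is a quotient of $X'_{\bar\eta}$ together with its branch locus. So $d(y)\le d(x')$. Hence $d(y)\le d(x)$, which is impossible because $x\in\overline{\{y\}}$ and $x\ne y$. $\square$

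*Proof of Theorem 4.3.* For a finite group $G$, let $U_G\subset\mathcal M$ be the set of points $y$ such that $G$ is a quotient of $\pi_1^t(y)$. This set is open (cf. [St], Proposition 4.2, and [HYZ], §2.2). Indeed, its preimage in $\mathcal N$ is stable under generisation. With each point, that preimage also contains a dense open subset of the closure of the point, because a connected tame $G$-cover spreads out.

Let $\mathcal Z$ be the complement of the union of the $U_G$, taken over all $G$ that are not quotients of $\pi_1^t(x)$. As $\mathcal M$ is noetherian, finitely many groups $G_1,\dots,G_r$ suffice to define $\mathcal Z$.

Suppose $\pi_1^t(x')\simeq\pi_1^t(x)$. Then $x'\in\mathcal Z$. Let $y$ be the generic point of a component of $\mathcal Z$ containing $x'$. Every finite quotient of $\pi_1^t(y)$ is a quotient of $\pi_1^t(x')$, because $y\in\mathcal Z$. The converse holds by specialisation. So $\pi_1^t(y)\simeq\pi_1^t(x')$, and $y=x'$ by Theorem 4.1. $\square$

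*Proof of Corollary 4.4.* For a prime $\ell\ne p$, the maximal abelian pro-$\ell$ quotient of the tame fundamental group has rank $2g+\max(n-1,0)$. So only finitely many types $(g,n)$ occur for a given $\Pi$. By Theorem 4.3, only finitely many moduli points $x$ occur for each type.

Two curves over $k$ with the same moduli point $x$ correspond to two embeddings of the finitely generated field $\kappa(x)$ into $k$. These embeddings differ by an automorphism of $k$, so the curves are isomorphic as schemes. $\square$

## References

[FJ] Fried, M. D., Jarden, M., *Field arithmetic*, third edition, Springer, 2008.

[Fs] Fushimi, T., Non-isomorphy of specialisation maps of fundamental groups of algebraic curves in positive characteristic (in Japanese), conference report, Hokkaido University, 2025.

[Fu] Fulton, W., Hurwitz schemes and irreducibility of moduli of algebraic curves, Ann. of Math. 90 (1969), 542–575.

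[HS] Harbater, D., Stevenson, K., Patching and thickening problems, J. Algebra 212 (1999), 272–304.

[HYZ] Hu, Z., Yang, Y., Zong, R., Topology of moduli spaces of curves and anabelian geometry in positive characteristic, Forum Math. Sigma 12 (2024), e33; arXiv:2301.04864.

[I] Ihara, Y., Lifting curves over finite fields together with the characteristic correspondence $\Pi+\Pi'$, J. Algebra 75 (1982), 452–483.

[L] Langer, A., Semistable sheaves in positive characteristic, Ann. of Math. 159 (2004), 251–276.

[PS] Pop, F., Saïdi, M., On the specialization homomorphism of fundamental groups of curves in positive characteristic, in *Galois groups and fundamental groups*, MSRI Publ. 41 (2003), 107–118.

[R] Raynaud, M., Sur le groupe fondamental d'une courbe complète en caractéristique $p>0$, Proc. Sympos. Pure Math. 70 (2002), 335–351.

[S] Saïdi, M., On complete families of curves with a given fundamental group in positive characteristic, Manuscripta Math. 118 (2005), 425–441.

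[SGA1] Grothendieck, A., *Revêtements étales et groupe fondamental*, Lecture Notes in Math. 224, Springer, 1971.

[ST] Saïdi, M., Tamagawa, A., Variation of fundamental groups of curves in positive characteristic, arXiv:1510.06867.

[St] Stevenson, K., Galois groups of unramified covers of projective curves in characteristic $p$, J. Algebra 182 (1996), 770–804.

[SY] Sugiyama, Y., Yasuda, S., Belyi's theorem in characteristic two, Compos. Math. 156 (2020), 325–339; arXiv:1708.03036.

[T1] Tamagawa, A., On the tame fundamental groups of curves over algebraically closed fields of characteristic $>0$, in *Galois groups and fundamental groups*, MSRI Publ. 41 (2003), 47–105.

[T2] Tamagawa, A., Finiteness of isomorphism classes of curves in positive characteristic with prescribed fundamental groups, J. Algebraic Geom. 13 (2004), 675–724.

[Y1] Yang, Y., On the admissible fundamental groups of curves over algebraically closed fields of characteristic $p>0$, Publ. RIMS 54 (2018), 649–678.

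[Y2] Yang, Y., Moduli spaces of fundamental groups of curves in positive characteristic I, arXiv:2010.01806.
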